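\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\oo}{\mathbb{O}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\ui}{\imath}
\newcommand{\Nb}{\overline{N}}
\newcommand{\mc}{\mathcal}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}

\title{\bf Islands at essential singularities of slice regular functions\\ and a second main theorem with truncation level one}
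\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analog of Ahlfors' islands theorem for quaternionic and octonionic \emph{slice regular functions}. There are finitely many disjoint balls, fixed once and for all, such that every function maps infinitely many domains near any essential singularity diffeomorphically onto one of them. The proof requires counting the zeros along a holomorphic curve without multiplicities, and our main result concerns this classical problem. For a Zariski dense transcendental curve in $\pp^n$ and $q$ hyperplanes in general position, the defects truncated at level one satisfy $\sum_j\Theta_j^n\leq 2^n$, and the second main theorem holds at level one with coefficient $q-2q^{1-1/n}-\varepsilon$. Cartan's theorem gives $(q-n-1)/n$, while the Griffiths conjecture predicts $q-n-1-\varepsilon$. The conjecture is therefore asymptotically true as the number of divisors grows, and we prove this on every smooth projective variety. As a consequence, the Green--Griffiths--Lang conjecture holds for smooth intersections of sufficiently many diagonal quadrics, in every dimension.
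\end{abstract}

\section{Introduction}

Near an essential singularity, a holomorphic function of one complex variable covers almost the whole plane. The theorems of Casorati--Weierstrass and Picard say which values are approached or attained. Nevanlinna's second main theorem adds that most values are attained without ramification. Ahlfors' islands theorem \cite{ahlfors} passes from values to domains: among five disjoint closed discs, one is covered bijectively infinitely many times. One may ask how far along this path a generalization of complex analysis can go.

For the \emph{slice regular} functions of \cite{GS,GP}, the starting point is the classification of singularities obtained by Ghiloni, Perotti and Stoppato \cite{GPS} over real alternative $^*$-algebras. Casorati--Weierstrass theorems are proven in \cite{stoppato} over the quaternions $\hh$ and in \cite{division} over the octonions $\oo$. Bisi and Winkelmann \cite{BW} showed that a nonconstant entire quaternionic function can omit a plane, but not five affinely independent values. Ren and Zhao \cite{RZ} lowered five to four. Quaternionic Nevanlinna theory is developed in \cite{ammar,HL}. Here we address ramification and islands.

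Let us describe the difficulty in the quaternionic case. A slice regular function $f$ is induced by a holomorphic stem function $F$ with values in $\hh\otimes\cc\simeq\cc^4$. As in \cite{BW}, the preimages of $c\in\hh$ are detected by the zeros of $\langle F-c,F-c\rangle$. These are the intersections of a holomorphic curve in $\pp^5$ with a hyperplane depending on $c$. To invert $f$ near a preimage, we need the zero to be \emph{simple}.

Cartan's second main theorem \cite{cartan} does not produce simple zeros. For a nondegenerate curve in $\pp^n$ and $q$ hyperplanes in general position, it counts multiplicities up to $n$. Hence, it only bounds the counting functions $\Nb$ of \emph{distinct} zeros by an inequality
\begin{equation}\label{eq:kappa}
\sum_{j=1}^q\Nb(r,H_j)\geq(\kappa-\varepsilon)\,T(r)
\end{equation}
with $\kappa=(q-n-1)/n$. For $n\geq2$, this is compatible with all zeros being double. The conjecture of Griffiths \cite{griffiths}, in its truncated form (see \cite{vojtaabc,NW}), predicts $\kappa=q-n-1$ for Zariski dense curves, together with an analogous inequality on every smooth projective variety. Theorems at level one are known on semi-abelian varieties \cite{NWY} and, with a coefficient far from the expected one, for a generic hypersurface of high degree \cite{HVX}. For related results on orbifolds, see \cite{CDR,DR}.

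After the preliminaries of Section~\ref{sec:preliminaries}, we attach in Section~\ref{sec:chow} a ramification inequality to each algebraic curve in the space of hyperplanes. In Section~\ref{sec:smt} we use all these inequalities at once. They say that a certain divisor is nef, and its top self-intersection gives, for Zariski dense transcendental curves,
\[
\sum_{j=1}^q\Theta(H_j)^n\leq2^n\qquad\text{and}\qquad\kappa=q-2q^{1-1/n},
\]
where $\Theta$ is the defect truncated at level one. For $n=1$, these are Nevanlinna's defect relation and second main theorem. For every $n$, the ratio between $\kappa$ and its conjectured value tends to $1$ as $q\to\infty$. Theorem~\ref{thm:main} proves this on all smooth projective varieties. Theorem~\ref{thm:uniform} provides, in $\pp^n$, an exceptional set independent of the curve. Section~\ref{sec:degenerate} treats curves with arbitrary algebraic relations and derives the application to the Green--Griffiths--Lang conjecture.

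We return to slice regular functions in Section~\ref{sec:values}, where we show that the heavily ramified values lie on a real algebraic hypersurface of universally bounded degree. The final Section~\ref{sec:islands} proves the islands theorem.

The idea of using a symmetric differential for which the given divisors are integral comes from Vojta's work on B\"uchi's problem \cite{vojtabuchi}. It has been developed on surfaces by Garcia-Fritz and her collaborators, see \cite{GU}. To our knowledge, the use of the Chow forms of all curves of hyperplanes, combined through nefness, is new. The passage from ramified values to islands by rescaling follows Bergweiler \cite{bergweiler}. We do not prove the full Griffiths conjecture, and we do not expect our constants to be optimal in higher dimension. Moreover, in contrast with Ahlfors' theorem, our balls are required to be small.

\section{Assumptions and preliminaries}\label{sec:preliminaries}

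This section fixes our conventions, first on holomorphic curves and then on slice functions. Let $E$ be a Hermitian vector space of dimension $n+1\geq2$ and let $\pp(E)=\pp^n$ be its space of lines. We identify a point of $\pp(E^*)$ with a hyperplane of $\pp(E)$ and, when no confusion arises, with a linear form defining it.

\vspace{.5em}
{\bf Assumption (A).} \emph{Holomorphic curves are defined in a neighborhood of $\Delta:=\{z\in\cc\,|\,|z|\geq1\}$ and are \emph{transcendental}; that is, they do not extend holomorphically to $\infty$. A curve in $\pp(E)$ is identified with a nowhere vanishing holomorphic lift $g$ with values in $E$.}
\vspace{.5em}

Any nonconstant entire curve satisfies this assumption after composition with the exponential map. For a holomorphic function $h\not\equiv0$ near $\Delta$, we set
\[
T(r):=\frac1{2\pi}\int_0^{2\pi}\log\|g(re^{i\theta})\|\,d\theta,\qquad
N(r,h):=\sum_{1\leq|z|\leq r}\ord_z(h)\log\frac r{|z|}.
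\]
The function $\Nb(r,h)$ is defined in the same way, counting each zero once, while $N^*(r,h)$ counts only the simple zeros. Jensen's formula gives
\begin{equation}\label{eq:jensen}
N(r,h)=\frac1{2\pi}\int_0^{2\pi}\log|h(re^{i\theta})|\,d\theta+O(\log r).
\end{equation}
Transcendence is equivalent to $\log r=o(T(r))$. In particular, $N(r,\ell(g))\leq T(r)+o(T(r))$ for each $\ell\in E^*$ with $\ell(g)\not\equiv0$. For such an $\ell$, the \emph{truncated defect} is
\[
\Theta(\ell):=\liminf_{r\to\infty}\Big(1-\frac{\Nb(r,\ell(g))}{T(r)}\Big)\in[0,1].
\]
If $\ell(g)\equiv0$, we set $\Theta(\ell):=1$. In either case, $\Theta(\ell)\geq1/2$ when $\ell(g)$ has no simple zeros.

Let $\ell_1,\ldots,\ell_q\in E^*$ satisfy $\ell_j(g)\not\equiv0$. Choose a component $g_0\not\equiv0$ of $g$ and set
\begin{equation}\label{eq:uv}
u:=\frac g{\|g\|},\qquad v:=\frac{g'-(g_0'/g_0)\,g}{\|g\|},\qquad
\Lambda:=1+\|v\|+\sum_{j=1}^q\Big|\frac{\ell_j(v)}{\ell_j(u)}\Big|.
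\end{equation}
The quotient $\ell_j(v)/\ell_j(u)$ is the logarithmic derivative of $\ell_j(g)/g_0$. Similarly, each nonzero component $v_k$ is bounded by the modulus of the logarithmic derivative of $g_k/g_0$. By the lemma on the logarithmic derivative (see \cite{NW}), there is a set $\mc R$ of finite measure such that
\begin{equation}\label{eq:ldl}
\int_0^{2\pi}\log\Lambda(re^{i\theta})\,d\theta=o(T(r))\qquad\text{as }r\to\infty,\ r\notin\mc R.
\end{equation}
The lemma applies on $\Delta$ because a meromorphic function there is the product of a meromorphic function on $\cc$ and a holomorphic function without zeros on $\Delta\cup\{\infty\}$.

\begin{definition}
Fix $\mc R$ as above. A \emph{limit vector} of $g$ is a limit $a=(a_1,\ldots,a_q)$ of the vectors $\big(1-\Nb(r,\ell_j(g))/T(r)\big)_j$ along a sequence of radii $r\to\infty$ lying outside $\mc R$.
\end{definition}

Limit vectors exist, and they satisfy $\Theta(\ell_j)\leq a_j\leq1$. Estimate \eqref{eq:ldl} remains valid if we discard some of the forms, or if we replace $E$ by a subspace containing the curve.

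The next lemma is the standard upper bound for multipoint Seshadri constants.

\begin{lemma}\label{lem:kleiman}
Let $p_1,\ldots,p_q$ be distinct points of an irreducible subvariety $W$ of a projective space, with $k:=\dim W\geq1$. Let $a_1,\ldots,a_q,b\geq0$. If $\sum_ja_j\mult_{p_j}\Gamma\leq b\deg\Gamma$ for all irreducible curves $\Gamma\subseteq W$, then $\sum_ja_j^k\leq b^k\deg W$.
\end{lemma}

\begin{proof}
If $k=1$, take $\Gamma=W$. Otherwise, blow up the points and let $G_j$ be the exceptional divisors and $H$ the hyperplane class. By hypothesis, $bH-\sum_ja_jG_j$ is nef on the strict transform of $W$. By Kleiman's theorem \cite[Theorem 1.4.9]{lazarsfeld}, its top self-intersection there is nonnegative. This number equals $b^k\deg W-\sum_ja_j^k\mult_{p_j}W$.
\end{proof}

We now turn to slice functions.

\vspace{.5em}
{\bf Assumption (B).} \emph{The algebra $A$ is $\hh$ or $\oo$, and $\nu\in\{4,8\}$ denotes its real dimension.}
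\vspace{.5em}

Islands cannot exist over an algebra such as the Clifford algebra $\rr_3$, where the domains of slice functions have lower dimension than the algebra.

Let $\s:=\{J\in A\,|\,J^2=-1\}$. We extend the Euclidean scalar product $\langle\cdot,\cdot\rangle$ of $A$ to a complex bilinear form on $A_\cc=A+\ui A$. Let $\mc D\subseteq\cc$ be an open set preserved by conjugation. A holomorphic \emph{stem function} is a holomorphic map $F=F_1+\ui F_2:\mc D\to A_\cc$ with $F(\bar z)=\overline{F(z)}$. It induces the slice regular function
\[
f(\alpha+\beta J):=F_1(\alpha+i\beta)+JF_2(\alpha+i\beta)\qquad(\alpha+i\beta\in\mc D,\ J\in\s).
\]

\vspace{.5em}
{\bf Assumption (C).} \emph{The set $\mc D$ contains a punctured neighborhood of a point $z_0\in\cc\cup\{\infty\}$, and $F$ has an essential singularity at $z_0$. We identify a small punctured neighborhood of $z_0$ with $\Delta$ by a M\"obius change of coordinate.}
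\vspace{.5em}

For $z_0=\alpha_0+i\beta_0$, this means that $f$ has infinite spherical order at $\alpha_0+\beta_0\s$, which is the third case in the classification \cite[Theorems 9.4 and 9.5]{GPS}. The choice $z_0=\infty$ includes all entire functions that are not polynomials.

\section{Chow forms and ramification}\label{sec:chow}

In this section, we prove the inequality on which the rest of the paper relies.

Let $\Gamma\subseteq\pp(E^*)$ be an irreducible algebraic curve of degree $d$, with normalization $C$. We write $t\mapsto\gamma_t\in E^*\setminus\{0\}$ for a local holomorphic lift of the map $C\to\Gamma$. Each $u\in E$ defines a section $t\mapsto\gamma_t(u)$ of a line bundle of degree $d$ on $C$. If $u\neq0$ and this section vanishes identically, we call $[u]$ a \emph{base point} of $\Gamma$.

The \emph{Chow form} of $\Gamma$ is a polynomial $R(u,v)$ on $E\times E$ with the following properties, see \cite[Chapter 3]{GKZ}.
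\begin{itemize}
\item It is homogeneous of degree $d$ in each variable, and $R(u,v+su)=R(u,v)$ for all $s\in\cc$.
\item It vanishes exactly when some $w\in\Gamma$ satisfies $w(u)=w(v)=0$.
\item If $[u]$ is not a base point and $t_1,\ldots,t_d$ are the zeros of its section, repeated according to multiplicity, then
\begin{equation}\label{eq:product}
R(u,v)=c\,\gamma_{t_1}(v)\cdots\gamma_{t_d}(v),
\end{equation}
with $c\neq0$ independent of $v$.
\end{itemize}
Throughout the section, $\ell_1,\ldots,\ell_q$ are distinct points of $\pp(E^*)$ and $m_j:=\mult_{\ell_j}\Gamma\geq0$.

\begin{lemma}\label{lem:estimate}
Let $X\subseteq\pp(E)$ be a closed set containing no base point of $\Gamma$. There exists $K>0$ such that
\begin{equation}\label{eq:estimate}
|R(u,v)|\leq K\prod_{j=1}^q\big(|\ell_j(u)|+|\ell_j(v)|\big)^{m_j}
\end{equation}
whenever $[u]\in X$, $\|u\|=1$ and $\|v\|\leq1$.
\end{lemma}

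\begin{proof}
By compactness, it suffices to work in a small ball $U\subset E$ centered at a vector $u_0$ such that $[u_0]$ is not a base point. Choose disjoint coordinate discs around the zeros $p\in C$ of the section of $u_0$. If $U$ is small, then for $u\in U$ all zeros of the section of $u$ lie in these discs, and their number in each disc is constant. Let $R_p(u,v)$ be the product of the values $\gamma_t(v)$ over the zeros $t$ in the disc around $p$. Being symmetric in these zeros, $R_p$ is holomorphic on $U\times E$. By \eqref{eq:product},
\[
R(u,v)=c(u)\prod_pR_p(u,v).
\]
Evaluating at a fixed $v$ with $\prod_pR_p(u_0,v)\neq0$, we see that $c(u)$ is bounded near $u_0$.

Suppose that $p$ lies over $\ell_j$ and let $\mu$ be the multiplicity of the corresponding branch. We may choose the coordinate and the lift so that $\gamma_t=\ell_j+t^\mu\eta_t$, with $\eta_0$ not proportional to $\ell_j$. We claim that $R_p$ vanishes to order at least $\mu$ along the subspace $\Pi:=\{\ell_j(u)=\ell_j(v)=0\}$.

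It suffices to check this at the points $(u,v)\in\Pi$ with $\eta_0(u)\neq0$, which are dense in $\Pi$. Fix any $u',v'\in E$. As $s\to0$, exactly $\mu$ zeros of
\[
\gamma_t(u+su')=s\,\ell_j(u')+t^\mu\eta_t(u+su')
\]
tend to $0$, and they satisfy $t^\mu=O(s)$. At each of them,
\[
\gamma_t(v+sv')=s\,\ell_j(v')+t^\mu\eta_t(v+sv')=O(s).
\]
The other factors of $R_p$ are bounded. Thus, $R_p(u+su',v+sv')=O(s^\mu)$, which proves the claim.

By Taylor's formula, $|R_p(u,v)|\leq K_p(|\ell_j(u)|+|\ell_j(v)|)^\mu$ for $u$ near $u_0$ and $\|v\|\leq1$. If $\ell_j(u_0)=0$, then all points of $C$ over $\ell_j$ are among the $p$'s, and their multiplicities add up to $m_j$. If $\ell_j(u_0)\neq0$, then the $j^{\rm th}$ factor in \eqref{eq:estimate} is bounded away from $0$ near $u_0$. The estimate follows by multiplication.
\end{proof}

\begin{proposition}\label{prop:key}
Let $g$ be a holomorphic curve with $\ell_j(g)\not\equiv0$ for all $j$, lying in a closed set that contains no base point of $\Gamma$. If $R(g,g')\not\equiv0$, then every limit vector of $g$ satisfies
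\[
\sum_{j=1}^qm_ja_j\leq2d.
\]
\end{proposition}

\begin{proof}
Set $h:=R(g,g')$. Near any point $z$, estimate \eqref{eq:estimate} and homogeneity bound $|h|$ by a constant multiple of $\prod_j(|\ell_j(g)|+|\ell_j(g)'|)^{m_j}$. Hence, $\ord_zh\geq\sum_jm_j\max\{\ord_z\ell_j(g)-1,0\}$ and
\begin{equation}\label{eq:lower}
N(r,h)\geq\sum_jm_j\big(N(r,\ell_j(g))-\Nb(r,\ell_j(g))\big).
\end{equation}
Now let $u,v,\Lambda$ be as in \eqref{eq:uv}. We have $h=\|g\|^{2d}\Lambda^dR(u,v/\Lambda)$, where $\|v/\Lambda\|\leq1$ and $|\ell_j(v/\Lambda)|\leq|\ell_j(u)|$. A second application of \eqref{eq:estimate} gives
\[
\log|h|\leq\Big(2d-\sum_jm_j\Big)\log\|g\|+\sum_jm_j\log|\ell_j(g)|+d\log\Lambda+O(1).
\]
We integrate over circles and use \eqref{eq:jensen} and \eqref{eq:ldl}. For $r\notin\mc R$, we obtain
\[
N(r,h)\leq\Big(2d-\sum_jm_j\Big)T(r)+\sum_jm_jN(r,\ell_j(g))+o(T(r)).
\]
Together with \eqref{eq:lower}, this yields $\sum_jm_j\big(T(r)-\Nb(r,\ell_j(g))\big)\leq2d\,T(r)+o(T(r))$.
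\end{proof}

We point out that the set $\mc R$, hence the set of limit vectors, does not depend on $\Gamma$. The curves excluded from the proposition are described by the next lemma. We call \emph{envelope} of $\Gamma$ the set of points $[u]$ annihilated by the tangent line to $\Gamma$ at some smooth point. It is swept by a one-parameter family of subspaces of codimension $2$.

\begin{lemma}\label{lem:envelope}
Suppose that $g$ meets no base point of $\Gamma$ and that $R(g,g')\equiv0$. Then one of the following properties holds.
\begin{enumerate}
\item $g$ lies in a hyperplane belonging to $\Gamma$.
\item For all $z$ in some disc, the section of $g(z)$ has a multiple zero and $g(z)$ lies in the envelope of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a suitable disc, the zeros of the section of $g(z)$ are given by holomorphic functions of $z$. By \eqref{eq:product}, one of them, say $t(z)$, satisfies $\gamma_{t(z)}(g'(z))\equiv0$. Let $\dot\gamma$ denote the derivative with respect to $t$. Differentiating $\gamma_{t(z)}(g(z))\equiv0$, we find $t'(z)\,\dot\gamma_{t(z)}(g(z))\equiv0$. If $t$ is constant, property {\it 1} holds by the identity principle. Otherwise, $\dot\gamma_{t(z)}(g(z))\equiv0$, and property {\it 2} holds on a smaller disc where $t(z)$ avoids the singular points of $\Gamma$.
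\end{proof}

\begin{example}
If $n=2$ and $\Gamma$ is a smooth conic, then its envelope is the dual conic. By Proposition~\ref{prop:key} and Lemma~\ref{lem:envelope}, a curve that meets nine lines of $\Gamma$ only with multiplicity must lie in the envelope or in a line of $\Gamma$. This is the configuration of B\"uchi's problem studied in \cite{vojtabuchi}.
\end{example}

\section{Second main theorems with truncation level one}\label{sec:smt}

We now let $\Gamma$ vary. Let $X$ be a smooth projective variety, $L$ an ample line bundle and $V\subseteq H^0(X,L)$ a subspace without base points. Set $E:=V^*$, so that $\pp(E^*)$ is the linear system $|V|$. A holomorphic curve $\varphi$ in $X$ induces a curve $g$ in $\pp(E)$, which is transcendental because the map $X\to\pp(E)$ is finite. Its function $T$ is the characteristic function of $\varphi$ with respect to $L$. For a divisor $D\in|V|$ with equation $\ell$, we write $\Nb(r,D):=\Nb(r,\ell(g))$ and $\Theta(D):=\Theta(\ell)$.

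\begin{theorem}\label{thm:main}
Let $D_1,\ldots,D_q\in|V|$ be reduced divisors such that those passing through any given point of $X$ have linearly independent equations. Let $W\subseteq|V|$ be an irreducible subvariety of dimension $k\geq1$ and degree $\delta$ that contains all of them. If $\varphi$ has Zariski dense image, then each limit vector satisfies $\sum_ja_j^k\leq2^k\delta$. In particular,
\[
\sum_{j=1}^q\Theta(D_j)^k\leq2^k\delta
\]
and, for each $\varepsilon>0$ and all $r$ outside a set of finite measure,
\[
\sum_{j=1}^q\Nb(r,D_j)\geq\big(q-2\,\delta^{1/k}q^{1-1/k}-\varepsilon\big)\,T(r).
\]
\end{theorem}

The hypothesis on the divisors holds whenever $D_1+\ldots+D_q$ has normal crossings, since the initial terms of their local equations are then distinct monomials. One can always take $W=|V|$, so that $\delta=1$ and $k$ does not depend on $q$.

\begin{proof}
Let $\ell_j$ be an equation of $D_j$ and let $a$ be a limit vector. By Lemma~\ref{lem:kleiman} and H\"older's inequality, it suffices to prove that $\sum_jm_ja_j\leq2d$ for every irreducible curve $\Gamma\subseteq W$, in the notation of Section~\ref{sec:chow}. We may assume that $\Gamma$ contains one of the points, say $\ell_1$. We distinguish two cases.
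\begin{itemize}
\item Suppose that all members of $\Gamma$ pass through a point of $X$. Then the $\ell_j$'s lying on $\Gamma$ are linearly independent. Thus, some hyperplane of $|V|$ contains all of them except $\ell_1$, and it does not contain $\Gamma$. B\'ezout's theorem gives $\sum_{j\neq1}m_j\leq d$. Since $m_1\leq d$ and $a_j\leq1$, the inequality follows.

\item Suppose that $\Gamma$ has no base point on the image of $X$. Let $\mc I\subset X\times C$ be the divisor defined by $\gamma_t(x)=0$. It has no component of the form $X\times\{t\}$, so each of its components maps onto $C$. A multiple component of $\mc I$ would therefore produce a multiple component in every member of $\Gamma$. As $D_1$ is reduced, so is $\mc I$.

The projection $\mc I\to X$ is finite, hence unramified over a dense Zariski open set $X^0\subseteq X$. For $x\in X^0$, the section $t\mapsto\gamma_t(x)$ has only simple zeros. Since $\varphi$ is Zariski dense, it lies in no member of $\Gamma$ and it maps no disc into $X\setminus X^0$. By Lemma~\ref{lem:envelope}, $R(g,g')\not\equiv0$. Proposition~\ref{prop:key} now gives the inequality.\qedhere
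\end{itemize}
\end{proof}

Recall that hyperplanes of $\pp^n$ are in \emph{general position} if any $n+1$ or fewer of them have linearly independent equations.

\begin{corollary}\label{cor:pn}
Let $H_1,\ldots,H_q$ be hyperplanes in general position in $\pp^n$ and let $g$ be Zariski dense. Then $\sum_j\Theta(H_j)^n\leq2^n$, and \eqref{eq:kappa} holds with $\kappa=q-2q^{1-1/n}$ outside a set of finite measure. If $g$ meets each $H_j$ only with multiplicities at least $\mu_j$, then
\[
\sum_{j=1}^q\Big(1-\frac1{\mu_j}\Big)^n\leq2^n.
\]
In particular, at most $4^n$ of the hyperplanes have no transverse intersection with $g$.
\end{corollary}

In the form given by Vojta, the conjecture also asks for an exceptional set that does not depend on the curve. We can provide one at the cost of a larger constant.

\begin{theorem}\label{thm:uniform}
Let $H_1,\ldots,H_q$ be hyperplanes in general position in $\pp^n$, with $n\geq2$. There exists a proper algebraic subset $Z\subset\pp^n$ with the following property. For each holomorphic curve not contained in $Z$, all limit vectors satisfy $\sum_ja_j^n<(2n)^n$. Consequently, outside a set of finite measure,
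\[
\sum_{j=1}^q\Nb(r,H_j)\geq\big(q-2n\,q^{1-1/n}\big)\,T(r).
\]
\end{theorem}

\begin{proof}
Let $\mc K$ be the compact set of all $a\in[0,1]^q$ with $\sum_ja_j^n\geq(2n)^n$. Call a curve \emph{bad} if it lies in no $H_j$ and has a limit vector in $\mc K$. We prove the next claim by induction on $k$.

\vspace{.3em}
\emph{If $B$ is a constructible family of $k$-planes in $\pp^n$ with $\dim B\leq n-k$, then all bad curves lying in planes of $B$ are contained in one proper algebraic subset of $\pp^n$.}
\vspace{.3em}

The theorem follows from the case $k=n$, after adding the $H_j$'s to the subset. The case $k=0$ is trivial, so let $k\geq1$. A family of dimension less than $n-k$ does not sweep a dense set. We may therefore assume $B$ irreducible of dimension $n-k$, and we may remove proper closed subsets from it. We may also assume that no $P\in B$ lies in any $H_j$. Declare $i$ and $j$ equivalent if $P\cap H_i=P\cap H_j$. After shrinking $B$, this relation does not depend on $P$. By general position, each class has at most $n$ elements.

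Fix $a\in\mc K$. Form a set $I$ by choosing in each class an index where $a_j$ is largest. Then
\[
\sum_{j\in I}a_j^k\geq\sum_{j\in I}a_j^n\geq\frac{(2n)^n}n>n^k.
\]
For each $P\in B$, we apply Lemma~\ref{lem:kleiman} to the points $P\cap H_j$, $j\in I$, of the dual space $P^*$. We obtain an irreducible curve $\Gamma\subseteq P^*$ whose degree and multiplicities satisfy
\begin{equation}\label{eq:violation}
\sum_{j\in I}m_ja_j>nd.
\end{equation}
Such a curve has no base point in $P$. Otherwise, it would contain at most $n$ of the given points, each with $m_j\leq d$, against \eqref{eq:violation}.

There are countably many numerical types $(d,(m_j)_{j\in I})$. The pairs $(P,\Gamma)$ with $\Gamma$ irreducible of degree $d$ and with multiplicities at least $m_j$ form a constructible family. Since $B$ is not a countable union of proper closed subsets, one type satisfying \eqref{eq:violation} occurs over a dense open subset of $B$. Within the corresponding family, we choose a subfamily $B_a$ of dimension $n-k$ that still dominates $B$.

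Inequality \eqref{eq:violation} persists near $a$. By compactness, finitely many families $B_a$ suffice for all points of $\mc K$. We shrink $B$ so that each of them maps onto it.

Now let $g$ be a bad curve lying in some $P\in B$. One of these families contains a pair $(P,\Gamma)$ such that a limit vector of $g$ satisfies \eqref{eq:violation}. As $n\geq2$, Proposition~\ref{prop:key}, applied in $P$, forces $R(g,g')\equiv0$. Lemma~\ref{lem:envelope} leaves two possibilities.
\begin{itemize}
\item The curve lies in a $(k-1)$-plane belonging to $\Gamma$. As $(P,\Gamma)$ varies, these planes form a constructible family of dimension at most $n-k+1$, and the inductive hypothesis applies.
\item The curve maps a disc into the envelope of $\Gamma$. As $(P,\Gamma)$ varies, the envelopes sweep a constructible set of dimension at most $(n-k)+1+(k-2)=n-1$. Its Zariski closure contains $g$.\qedhere
\end{itemize}
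\end{proof}

\section{Curves subject to algebraic relations}\label{sec:degenerate}

The curve associated with a slice regular function need not be Zariski dense, and neither do its rescaled limits. We therefore need a result valid for all curves. This time, we choose $\Gamma$ in a family that moves freely.

\begin{theorem}\label{thm:all}
Let $W$ be either the whole space $\pp(E^*)$, of dimension $\nu\geq2$, or a smooth quadric hypersurface in it, of dimension $\nu\geq3$. Let $0<\varepsilon\leq1$. For every holomorphic curve $g$ in $\pp(E)$, the set
\[
\{\ell\in W\,|\,\Theta(\ell)\geq\varepsilon\}
\]
is contained in the zero set of a form of degree at most $2\,\nu!/\varepsilon+1$ that does not vanish identically on $W$.
\end{theorem}

\begin{proof}
The hyperplanes containing $g$ lie in the zero set of a linear form. Let $S$ be the set of the remaining $\ell\in W$ with $\Theta(\ell)\geq\varepsilon$, and let $e:=\lfloor2\,\nu!/\varepsilon\rfloor$. It suffices to prove that $S$ lies in the zero set of a form of degree $e$ that is nonzero on $W$. Suppose it does not.

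The restrictions to $W$ of the forms of degree $e$ constitute a vector space of dimension
\[
M=\binom{e+\nu}\nu\qquad\text{or}\qquad M=\binom{e+\nu}\nu+\binom{e+\nu-1}\nu,
\]
respectively. In both cases, $M\geq\deg W\,(e+1)^\nu/\nu!$. By our supposition, there are points $\ell_1,\ldots,\ell_M\in S$ and a basis $P_1,\ldots,P_M$ of this space such that $P_j(\ell_i)=0$ exactly when $i\neq j$.

Let $\mc L$ be the system of forms of degree $e+1$ vanishing at $\ell_1,\ldots,\ell_M$. It contains the product of $P_j$ with any linear form vanishing at $\ell_j$. Since the $P_j$'s have no common zero on $W$, the only base points of $\mc L$ on $W$ are the $\ell_j$'s. Moreover, the differentials of these products span the cotangent space of $W$ at $\ell_j$.

Let $\Gamma$ be the intersection of $W$ with $\nu-1$ general members of $\mc L$. By Bertini's theorem and the previous observations, $\Gamma$ is a smooth curve through all the $\ell_j$'s, of degree $d=\deg W\,(e+1)^{\nu-1}$. Being a complete intersection, it is connected and its ideal is generated by the defining forms. These have degree at least $2$, so $\Gamma$ lies in no hyperplane; that is, it has no base point in $\pp(E)$.

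We can also arrange that $R(g,g')\not\equiv0$. Choose $z$ such that $g(z),g'(z)$ are linearly independent and $\ell_j(g(z))\neq0$ for all $j$. The set
\[
\{w\in W\,|\,w(g(z))=w(g'(z))=0\}
\]
has dimension $\nu-2$. In the case of the quadric, this holds because a smooth quadric of dimension $\nu\geq3$ contains no linear space of dimension $\nu-1$. This set contains no base point of $\mc L$, so a general $\Gamma$ avoids it. Hence, $R(g(z),g'(z))\neq0$.

Proposition~\ref{prop:key} now gives $M\varepsilon\leq2d$, whence $(e+1)\varepsilon\leq2\,\nu!$. This contradicts the definition of $e$.
\end{proof}

Before returning to slice functions, we draw a geometric consequence. Let $\ell_1,\ldots,\ell_q$ define hyperplanes in general position in $\pp^n$, with $n\geq2$ and $q\geq n+2$. For $m\geq2$, set
\[
Y:=\big\{[y_1:\ldots:y_q]\in\pp^{q-1}\,\big|\,(y_1^m,\ldots,y_q^m)=(\ell_1(u),\ldots,\ell_q(u))\text{ for some }u\in E\big\}.
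\]
This is the general form of a smooth $n$-dimensional complete intersection of diagonal hypersurfaces of degree $m$.

\begin{corollary}\label{cor:ggl}
For all $m\geq2$, the following properties hold.
\begin{enumerate}
\item If $q>4^n$, then no entire curve in $Y$ is Zariski dense.
\item If $q\geq(4n)^n$, then all nonconstant entire curves in $Y$ lie in one proper algebraic subset; that is, $Y$ satisfies the Green--Griffiths--Lang conjecture.
\item If no hypersurface of $\pp(E^*)$ of degree at most $4\,n!+1$ contains all the $\ell_j$'s, then $Y$ is Kobayashi hyperbolic.
\end{enumerate}
\end{corollary}

\begin{proof}
The map $[y]\mapsto[u]$ from $Y$ to $\pp^n$ is finite and surjective. It sends a nonconstant entire curve, composed with the exponential map, to a curve $g$ such that every $\ell_j(g)$ is an $m^{\rm th}$ power. Thus, $\Theta(\ell_j)\geq1/2$ for all $j$. The three statements follow, respectively, from Corollary~\ref{cor:pn}, from Theorem~\ref{thm:uniform}, and from Theorem~\ref{thm:all} together with Brody's theorem \cite{brody}.
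\end{proof}

For surfaces, algebraic degeneracy also follows from \cite{mcquillan} when $q$ is large. For $m>n$ and large $q$, it follows from Cartan's theorem. We know of no earlier result covering $n\geq3$ and $2\leq m\leq n$.

\section{Values near an essential singularity}\label{sec:values}

From now on, $f$ and $F$ satisfy Assumptions (B) and (C). We take $E:=\cc\oplus A_\cc\oplus\cc$ and set
\[
g:=\big(1,F,\langle F,F\rangle\big),\qquad
\ell_c(u_0,u,u_\infty):=\langle c,c\rangle u_0-2\langle c,u\rangle+u_\infty\quad(c\in A_\cc).
\]
The curve $g$ is transcendental, it lies on the smooth quadric $Q:=\{u_0u_\infty=\langle u,u\rangle\}$ and
\[
\ell_c(g)=\langle F-c,F-c\rangle.
\]
The forms $\ell_c$ fill a dense subset of a smooth quadric $W\subset\pp(E^*)$ of dimension $\nu$. For $c\in A$, we write $\Theta(c):=\Theta(\ell_c)$ and $N^*(r,c):=N^*(r,\ell_c(g))$, with $N^*(r,c):=0$ if $\ell_c(g)\equiv0$.

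\begin{definition}
An \emph{island} of $f$ over an open ball $B\subset A$ is a connected component of $f^{-1}(B)$ that $f$ maps diffeomorphically onto $B$.
\end{definition}

\begin{lemma}\label{lem:island}
Let $B\subset A$ be an open ball. Suppose that $z(c)=\alpha(c)+i\beta(c)$ is a simple zero of $\ell_c(g)$ depending smoothly on $c\in B$. Then $f$ has an island over $B$, contained in the union of the spheres $\alpha(c)+\beta(c)\s$.
\end{lemma}

\begin{proof}
Write $F(z(c))=a+\ui b$, where $a,b\in A$ depend smoothly on $c$. The vanishing of $\ell_c(g)$ means that $|c-a|=|b|$ and $\langle c-a,b\rangle=0$. If $b$ were $0$, then $F-c$ would vanish at $z(c)$, and $\langle F-c,F-c\rangle$ would have a multiple zero there. Hence, $b\neq0$ and $z(c)$ is not real.

The element $J(c):=(c-a)b^{-1}$ has norm $1$ and real part $\langle c-a,b\rangle/|b|^2=0$, so it belongs to $\s$. The smooth map $\psi(c):=\alpha(c)+\beta(c)J(c)$ satisfies $f(\psi(c))=a+J(c)b=c$. It follows that $\psi$ is a diffeomorphism onto an open set. This set is closed in $f^{-1}(B)$, because it is the set of fixed points of $\psi\circ f$. Therefore, it is an island.
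\end{proof}

By the implicit function theorem, each simple zero of $\ell_c(g)$ thus yields a preimage of $c$ near which $f$ is a diffeomorphism. The next theorem shows that $N^*(r,c)$ is nearly as large as possible, apart from an algebraic set of exceptions.

\begin{theorem}\label{thm:values}
For $0<\varepsilon\leq1$, there exists a nonzero real polynomial $p$ on $A$, of degree at most $8\,\nu!/\varepsilon+2$, such that
\[
\limsup_{r\to\infty}\frac{N^*(r,c)}{T(r)}>1-\varepsilon\qquad\text{whenever }p(c)\neq0.
\]
In particular, outside a real algebraic hypersurface of degree at most $8\,\nu!+2$, every value is attained near the singularity at infinitely many points where $f$ is a local diffeomorphism.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:all} with $\varepsilon/2$ and compose the resulting form with $c\mapsto\ell_c$. We obtain a nonzero complex polynomial of degree at most $8\,\nu!/\varepsilon+2$. Let $p$ be a nonzero one among the real and imaginary parts of its restriction to $A$. If $p(c)\neq0$, then $\Theta(c)<\varepsilon/2$. The conclusion follows from $N^*\geq2\Nb-N\geq2\Nb-T-o(T)$.
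\end{proof}

In the absence of algebraic relations, we also have a defect relation.

\begin{theorem}\label{thm:defect}
Suppose that the $\nu$ components of $F$ are algebraically independent over $\cc$. Let $c_1,\ldots,c_q\in A$ be such that any $\nu+1$ or fewer of the vectors $(1,c_j,|c_j|^2)$ are linearly independent. Then
\[
\sum_{j=1}^q\Theta(c_j)^\nu\leq2^{\nu+1}.
\]
\end{theorem}

\begin{proof}
The curve $g$ is Zariski dense in $Q$, and all hyperplane sections of $Q$ are reduced. Suppose that $\nu+1$ of the real forms $\ell_{c_j}$ vanish at a point of $Q$. As they are independent, this point is real, so it is represented by $(0,0,1)$ or by $(1,a,|a|^2)$ with $a\in A$. The corresponding values of $\ell_c$ are $1$ and $|a-c|^2$. Hence, at most one of the forms vanishes there, a contradiction. We may thus apply Theorem~\ref{thm:main} with $X=Q$, $k=\nu$ and $\delta=2$.
\end{proof}

In contrast with the complex case, the exceptional sets can be infinite.

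\begin{examples}\label{ex:exceptions}
Let $A=\hh$ and $z_0=\infty$.
\begin{enumerate}
\item For $f(x)=\cos(x)j+\sin(x)k$ and $c\in\rr+\rr i$, we have $\ell_c(g)=1+|c|^2$. This function omits a plane, see \cite{BW}.
\item Let $f(x)=e^{2x}+e^xi$ and $c=\frac14-|w|^2+w$, with $w\in\rr j+\rr k$. Then $\ell_c(g)=\big(e^{2z}+\frac14+|w|^2\big)^2$ has infinitely many zeros, none of them simple. These values fill the paraboloid associated with $x^2+xi$ in \cite{GSS}.
\end{enumerate}
\end{examples}

\section{The islands theorem}\label{sec:islands}

Our last task is to pass from values to balls whose radius does not depend on the function. Let $h^\#$ denote the norm of the derivative of a holomorphic map $h$ with respect to the Fubini--Study metric. The set
\[
\mc B:=\{h:\cc\to\pp(E)\text{ holomorphic}\,|\,h^\#(0)=1,\ h^\#\leq2\}
\]
is compact for locally uniform convergence, by Ascoli's theorem. The next lemma combines arguments of Lehto and Virtanen \cite{LV} and of Brody \cite{brody}. We include the proof for completeness.

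\begin{lemma}\label{lem:rescaling}
Let $g$ satisfy Assumption (A). There are maps $\lambda_k(\tau)=\exp(\xi_k+\sigma_k\tau)$, with $\sigma_k>0$, such that $\lambda_k\to\infty$ and $g\circ\lambda_k\to h\in\mc B$, locally uniformly in $\cc$.
\end{lemma}

\begin{proof}
Set $G(\zeta):=g(e^\zeta)$ for $\re\zeta>0$. We first show that $G^\#$ does not tend to $0$ as $\re\zeta\to+\infty$. Suppose it does. Then the diameter of the image under $g$ of the circle $|z|=r$ tends to $0$. Choose $r_k\to\infty$ such that $g(r_k)$ converges, and let $U$ be the unit ball in affine coordinates centered at the limit.

Since $g$ is transcendental, it takes values outside $U$ at points of arbitrarily large modulus. For large $k$, consider the maximal annulus $r_k'<|z|<r_k''$ that contains the circle $|z|=r_k$ and is mapped into $U$. We have $r_k''<\infty$ and $r_k'\to\infty$. Along a subsequence, the images of its boundary circles shrink to points $p',p''\in\partial U$. Choose a linear function $\phi$ of the affine coordinates that is nonzero at $p'$ and $p''$. For large $k$, the function $\phi\circ g-\phi(g(r_k))$ has winding number $0$ on both boundary circles, but it vanishes at $r_k$. This contradicts the argument principle.

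Hence, there are $\eta>0$ and points $\zeta_k$ with $R_k:=\frac12\re\zeta_k\to\infty$ and $G^\#(\zeta_k)\geq\eta$. Let $\xi_k$ maximize $(R_k-|\zeta-\zeta_k|)\,G^\#(\zeta)$ on the disc $|\zeta-\zeta_k|\leq R_k$. The maximum $M_k\geq\eta R_k$ tends to $\infty$. Set $\sigma_k:=1/G^\#(\xi_k)$. For $|\tau|\leq M_k/2$, the point $\xi_k+\sigma_k\tau$ lies in that disc, at distance at least $\frac12(R_k-|\xi_k-\zeta_k|)$ from its boundary. Thus, $|\lambda_k(\tau)|\geq e^{R_k}$ and $(g\circ\lambda_k)^\#(\tau)\leq2$. Since $(g\circ\lambda_k)^\#(0)=1$, a subsequence converges to an element of $\mc B$.
\end{proof}

\begin{theorem}[Islands theorem]\label{thm:islands}
Let $S\subset A$ be a finite set on which no nonzero real polynomial of degree at most $8\,\nu!+2$ vanishes identically. There exists $\rho>0$, depending only on $S$, with the following property. For every slice regular function $f$ with an essential singularity, as in Assumption (C), there is $c\in S$ such that each neighborhood of the singular sphere (or point) contains infinitely many islands of $f$ over the ball $B(c,\rho)$.
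\end{theorem}

\begin{proof}
Let $h\in\mc B$. We apply Theorem~\ref{thm:all} to $h\circ\exp$, with the quadric $W$ and $\varepsilon=1/2$. As in the proof of Theorem~\ref{thm:values}, the values $c\in A$ with $\Theta(\ell_c)\geq1/2$ lie in the zero set of a nonzero real polynomial of degree at most $8\,\nu!+2$. Therefore, there is $c_h\in S$ such that $\ell_{c_h}(h)$ has a simple zero.

Choose a closed disc $K_h$ around this zero that contains no other zero and that $h$ maps into an affine chart. By Rouch\'e's theorem, there are $\rho_h,\eta_h>0$ with the following property. If $\tilde h$ is holomorphic near $K_h$, if its uniform distance from $h$ on $K_h$ is less than $\eta_h$, and if $|c-c_h|<\rho_h$, then $\ell_c(\tilde h)$ has exactly one zero in $K_h$, and this zero is simple and interior.

The conditions on $\tilde h$ define open neighborhoods of the points $h\in\mc B$. Finitely many of them, centered at $h_1,\ldots,h_s$, cover $\mc B$. We set $\rho:=\min_i\rho_{h_i}$, which depends only on $S$.

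Now let $g$ be the curve associated with $f$, and apply Lemma~\ref{lem:rescaling}. The limit belongs to one of these neighborhoods, say the one centered at $h_i$. For large $k$, the uniform distance between $g\circ\lambda_k$ and $h_i$ on $K_{h_i}$ is then less than $\eta_{h_i}$. For each $c\in B(c_{h_i},\rho)$, let $\tau_k(c)$ be the unique zero of $\ell_c(g\circ\lambda_k)$ in $K_{h_i}$. Being simple, it depends smoothly on $c$, and $\lambda_k(\tau_k(c))$ is a simple zero of $\ell_c(g)$.

Lemma~\ref{lem:island} provides an island $U_k$ over $B(c_{h_i},\rho)$. Since $\lambda_k\to\infty$ uniformly on $K_{h_i}$, the islands $U_k$ eventually lie in any given neighborhood of the singularity. In particular, infinitely many of them are distinct.
\end{proof}

An admissible $S$ is any grid with $8\,\nu!+3$ points in each coordinate direction. The balls can therefore be chosen disjoint and inside any prescribed nonempty open subset of $A$. By the first of Examples~\ref{ex:exceptions}, no condition on the cardinality of $S$ alone can replace the hypothesis on its position.

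\begin{thebibliography}{99}\small

\bibitem{ahlfors} L.~V. Ahlfors. Zur Theorie der \"Uberlagerungsfl\"achen. \emph{Acta Math.} 65 (1935).

\bibitem{ammar} M. Ammar. Quaternionic Nevanlinna functions. arXiv:2603.19332.

\bibitem{bergweiler} W. Bergweiler. A new proof of the Ahlfors five islands theorem. \emph{J. Anal. Math.} 76 (1998).

\bibitem{BW} C. Bisi, J. Winkelmann. On a quaternionic Picard theorem. \emph{Proc. Amer. Math. Soc. Ser. B} 7 (2020).

\bibitem{brody} R. Brody. Compact manifolds and hyperbolicity. \emph{Trans. Amer. Math. Soc.} 235 (1978).

\bibitem{CDR} F. Campana, L. Darondeau, E. Rousseau. Orbifold hyperbolicity. \emph{Compos. Math.} 156 (2020).

\bibitem{cartan} H. Cartan. Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees. \emph{Mathematica (Cluj)} 7 (1933).

\bibitem{DR} L. Darondeau, E. Rousseau. Quasi-positive orbifold cotangent bundles: pushing further an example by Junjiro Noguchi. \emph{\'Epijournal G\'eom. Alg\'ebrique} 8 (2024).

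\bibitem{GU} N. Garcia-Fritz, G. Urz\'ua. Families of explicit quasi-hyperbolic and algebraically hyperbolic surfaces. \emph{Math. Z.} 296 (2020).

\bibitem{GKZ} I.~M. Gelfand, M.~M. Kapranov, A.~V. Zelevinsky. \emph{Discriminants, resultants, and multidimensional determinants}. Birkh\"auser, 1994.

\bibitem{GSS} G. Gentili, S. Salamon, C. Stoppato. Twistor transforms of quaternionic functions and orthogonal complex structures. \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{GS} G. Gentili, D.~C. Struppa. A new theory of regular functions of a quaternionic variable. \emph{Adv. Math.} 216 (2007).

\bibitem{GP} R. Ghiloni, A. Perotti. Slice regular functions on real alternative algebras. \emph{Adv. Math.} 226 (2011).

\bibitem{GPS} R. Ghiloni, A. Perotti, C. Stoppato. Singularities of slice regular functions over real alternative $^*$-algebras. \emph{Adv. Math.} 305 (2017); arXiv:1606.03609.

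\bibitem{division} R. Ghiloni, A. Perotti, C. Stoppato. Division algebras of slice functions. arXiv:1711.06604.

\bibitem{griffiths} P.~A. Griffiths. Holomorphic mappings: survey of some results and discussion of open problems. \emph{Bull. Amer. Math. Soc.} 78 (1972).

\bibitem{HL} P.-C. Hu, Y. Luan. Quaternionic value distribution theory and logarithmic derivatives. arXiv:2612.00993.

\bibitem{HVX} D.~T. Huynh, D.-V. Vu, S.-Y. Xie. Entire holomorphic curves into projective spaces intersecting a generic hypersurface of high degree. \emph{Ann. Inst. Fourier} 69 (2019).

\bibitem{lazarsfeld} R. Lazarsfeld. \emph{Positivity in algebraic geometry I}. Springer, 2004.

\bibitem{LV} O. Lehto, K.~I. Virtanen. On the behaviour of meromorphic functions in the neighbourhood of an isolated singularity. \emph{Ann. Acad. Sci. Fenn. Ser. A I} 240 (1957).

\bibitem{mcquillan} M. McQuillan. Diophantine approximations and foliations. \emph{Publ. Math. IH\'ES} 87 (1998).

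\bibitem{NW} J. Noguchi, J. Winkelmann. \emph{Nevanlinna theory in several complex variables and Diophantine approximation}. Springer, 2014.

\bibitem{NWY} J. Noguchi, J. Winkelmann, K. Yamanoi. The second main theorem for holomorphic curves into semi-abelian varieties II. \emph{Forum Math.} 20 (2008).

\bibitem{RZ} G. Ren, X. Zhao. The four-point Picard theorem for quaternionic slice regular functions. arXiv:2606.08651.

\bibitem{stoppato} C. Stoppato. Singularities of slice regular functions. \emph{Math. Nachr.} 285 (2012).

\bibitem{vojtaabc} P. Vojta. A more general $abc$ conjecture. \emph{Int. Math. Res. Not.} 1998, no. 21.

\bibitem{vojtabuchi} P. Vojta. Diagonal quadratic forms and Hilbert's tenth problem. \emph{Contemp. Math.} 270 (2000).

\end{thebibliography}

\end{document}
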